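\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\begin{document}

\title{\bf Unconditional convergence of the immersed boundary method
for an elastic membrane in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Peskin's immersed boundary method converges for a closed
Hookean membrane moving in a three-dimensional viscous incompressible fluid.
The fluid grid is staggered, the discrete delta function has width $O(h)$,
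the markers may be arbitrarily dense, and no filter is added. For piecewise
smooth solutions, the $H^1$ error of the membrane and the $L^2$ error of the
velocity are $O(\tau+h^{1/2})$ for a semi-implicit Euler scheme in Stokes or
Navier--Stokes flow, and $O(\tau^2+h^{1/2})$ for a linearized Crank--Nicolson
scheme in Stokes flow. Neither result needs a relation between $\tau$ and $h$.
The scheme with explicit elastic force converges if $\tau\le ch^2$.
For Stokes flow the error is split by means of a time-discrete system, so
that its spatial part does not depend on $\tau$. That part is estimated
without assuming that the computed membrane remains a Lipschitz surface.
\end{abstract}

\section{Introduction}

The subject of this paper is the fluid--membrane system
\begin{align}
&\rho(u_t+u\cdot\nabla u)-\Delta u+\nabla p
=\int_S\Delta_SX(\theta,t)\,\delta_0(x-X(\theta,t))\,d\theta,
\qquad \dv u=0,\label{pde1}\\
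&X_t(\theta,t)=u(X(\theta,t),t),\label{pde2}
\end{align}
for $x\in\Omega=\R^3/\Z^3$, $\theta\in S$ and $t\in[0,T]$. Here $S\subset\R^3$
is a smooth closed connected surface and $\delta_0$ is the Dirac measure.
The velocity has mean zero, and the initial conditions are
\begin{equation}\label{ic}
X(\cdot,0)=X_0,\qquad u(\cdot,0)=u_0\quad\text{if }\rho>0 .
\end{equation}

The points of $S$ label the material points of a membrane with position $X$
and elastic energy $\frac12\int_S|\nabla_SX|^2$. The membrane is carried by a
fluid with velocity $u$, pressure $p$, unit viscosity and constant density
$\rho\ge0$. The case $\rho=0$ is known as the Peskin problem.

The two-dimensional analogue was shown to be well posed in \cite{LT,MRS} for
$\rho=0$ and in \cite{TW} for $\rho>0$. The three-dimensional Peskin problem
is studied in \cite{GKMS,GHKMZ}. The standard way to compute such flows is the
immersed boundary method \cite{P72,P02}. It solves for the fluid on a fixed
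grid of size $h$, and couples this grid to moving markers through a delta
function of width $O(h)$.

The convergence theory of the method is much more limited than its use.
Mori \cite{Mori} estimated the velocity generated by a given force on a curve
in two-dimensional Stokes flow, and deduced convergence for a small-amplitude
dynamic model. Further results for stationary problems are in \cite{LM,SS}.
Semi-implicit schemes with unconditional energy stability were found in
\cite{NFGK}. Tong \cite{Tong} let the width of the delta function tend to zero
in a two-dimensional problem without a grid, under either an a priori bound or
a Fourier truncation. Milewski and Peskin \cite{MP} proved convergence, with
$\tau\propto h^2$, for a particle whose delta function has a fixed width.
They point out that convergence for the fully coupled singular problem had
remained unproved. We know of no convergence theorem for the method applied to
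a moving membrane in three dimensions.

Since $\nabla u$ jumps across the membrane, the consistency error in the
energy norm is of order $h^{1/2}$. For a scheme of order $\kappa$ in time, an
energy argument can therefore give $\|e\|_{H^1(S)}\le C(\tau^\kappa+h^{1/2})$
for the error $e$ of the membrane. If the marker spacing is $k\le c_0h$, the
inverse inequality yields only
\begin{equation}
\|\nabla_Se\|_{L^\infty}\le Ck^{-1}(\tau^\kappa+h^{1/2}),
\end{equation}
which diverges for every choice of $\tau$. The energy bound even allows a
patch of area $h$ to collapse into one grid cell. A direct estimate of the
force on such a patch leads to
\begin{equation}\label{riccati}
y'\le C(h+y+y^2/h),\qquad y=\|e\|_{H^1}^2 .
\end{equation}
This controls $y$ only for a short time. It also requires the temporal error
to respect the scale $y=O(h)$, that is, $\tau=O(h^{1/(2\kappa)})$.

For Stokes flow we remove the time-step condition with the error splitting of
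Li, Gao and Sun \cite{LGS}; see also \cite{LS}. We prove that the solution
$Y^n$ of a time-discrete system is smooth uniformly in $\tau$, and then show
that the computed membrane satisfies
\begin{equation}
\|X_h^n-Y^n\|_{H^1}\le Ch^{1/2}
\end{equation}
with $C$ independent of $\tau$. For $\rho>0$ we compare with the exact
solution instead, and use the dissipation of the Euler scheme when $\tau$ is
large.

The spatial estimate has three ingredients.
First, the error is replaced by a Lipschitz truncation in the sense of Acerbi
and Fusco \cite{AF}. We construct it as a projection, of the kind used in
sandpile models \cite{Pri}, so that it can be differenced in time.
Second, the jump of the reference velocity gradient is moved next to the
truncated membrane, just outside the supports of the delta functions. The idea
of moving such a jump comes from the weak--strong uniqueness proof of Fischer
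and Hensel \cite{FH}.
Third, the work done on the remaining markers is shown to be a time difference
up to harmless terms. An average over $O(|\log h|)$ scales then removes the
last term in \eqref{riccati}.

Section 2 contains the scheme, the main theorem and the truncation lemma.
Section 3 treats the time-discrete system. The spatial error is estimated in
Section 4, and Section 5 records what remains open.

\section{The main result}
We use the staggered (MAC) grid, with $1/h$ an integer. The pressure lives on
$h\Z^3$ and the velocity component $v_\alpha$ on
$h\Z^3+\frac h2\mathbf e_\alpha$, all periodically. Set
\[
\partial^h_lv(x)=\frac{v(x+\frac h2\mathbf e_l)-v(x-\frac h2\mathbf e_l)}h,
\qquad
M_lv(x)=\frac{v(x+\frac h2\mathbf e_l)+v(x-\frac h2\mathbf e_l)}2 .
\]
The operators $\nabla_h$, $\dv_h$, $\Delta_h$ are built from $\partial^h_l$,
and $(v,w)_h=h^3\sum v\cdot w$. Let $V_h$ be the space of grid velocities with
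mean zero and $\dv_hv=0$. The convection term is
$N_h(v,w)_\alpha=\sum_l\partial_l^h(M_\alpha v_l\,M_lw_\alpha)$.
Since $M_lw\,\partial^h_lw=\frac12\partial^h_l(w^2)$, we have
$(N_h(v,w),w)_h=0$ for $v\in V_h$.

Let $\varphi$ be even, Lipschitz and compactly supported, with
\[
\sum_{j\in\Z}\varphi(r-j)=1,\qquad \sum_{j\in\Z}(r-j)\varphi(r-j)=0
\qquad(r\in\R).
\]
Peskin's four-point function \cite{P02} is an example. Put
$\delta_h(x)=h^{-3}\prod_l\varphi(x_l/h)$, extended periodically, and
\[
(E_hv)_\alpha(x)=h^3\sum_yv_\alpha(y)\,\delta_h(x-y).
\]
Let $b_l$ be the average over the centred segment of length $h$ in direction
$l$, and $b=b_1b_2b_3$. A field $w$ is restricted to the grid by
$(I_hw)_\alpha=b\prod_{l\ne\alpha}b_l\,w_\alpha$. Since
$\partial_l^h=\partial_lb_l$, we have $\dv_hI_hw=b^2\dv w$. Hence $I_h$ maps
divergence-free fields of mean zero into $V_h$.

The markers are the vertices $\theta_i\in S$ of a shape-regular, quasi-uniform
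polyhedral approximation of $S$, with mesh size
\[
k\le c_0h .
\]
No lower bound on $k$ is imposed. Let $S_k$ be the space of continuous
piecewise linear functions, scalar or vector valued, lifted to $S$. Let
$\phi_i$ be its nodal basis and $\Pi_k$ the nodal interpolation. We write
$a_k(q,q')$ for the integral of $\nabla q:\nabla q'$ over the polyhedron, and
$\mu_i\simeq k^2$ for the integral of $\phi_i$. For a set $B$ of markers let
\[
\mu(B)=\sum_{i\in B}\mu_i,\qquad
|q|_{s,B}=\Big(\sum_{i\in B}\mu_i|q_i|^s\Big)^{1/s},\qquad
\la q,q'\ra_k=\sum_i\mu_iq_i\cdot q_i',\qquad \bar q=\sum_i\mu_iq_i .
\]
We omit $B$ when it contains all markers. On $S_k$, the norm $|q|_s$ is
equivalent to that of $L^s(S)$, and $\en{q}^2=a_k(q,q)+|\bar q|^2$ is
equivalent to $\|q\|_{H^1}^2$. The symbol $\|\cdot\|$ denotes an $L^2$ norm,
continuous or discrete. The inner products of $L^2(\Omega)$ and $L^2(S)$ are
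$(\cdot,\cdot)$ and $\la\cdot,\cdot\ra$. Standard surface finite element
estimates \cite{DE} give
\begin{equation}\label{fem}
|a_k(\Pi_kY,q)+\la\Delta_SY,q\ra|\le Ck\|Y\|_{C^2}\|\nabla_Sq\|_{L^1},
\qquad q\in S_k .
\end{equation}

Let $t_n=n\tau$, $N\tau=T$. For a sequence $q^n$, with $q^{-1}=q^0$, write
\[
D_\tau q^{n+1}=\frac{q^{n+1}-q^n}\tau,\qquad
q^{n+\beta}=(1-\beta)q^n+\beta q^{n+1},\qquad
q^{*n}=q^n+\gamma(q^n-q^{n-1}).
\]
The immersed boundary method starts from $X_h^0=\Pi_kX_0$ and, if $\rho>0$,
from $u_h^0=I_hu_0$. It determines $u_h^{n+1}\in V_h$ and $X_h^{n+1}\in S_k$ by
\begin{align}
&\rho\big(D_\tau u_h^{n+1}+N_h(u_h^n,u_h^{n+1})\big)-\Delta_hu_h^{n+1}
+\nabla_hp_h^{n+1}=\sum_iF_i^n\,\delta_h(\cdot-X^{*n}_{h,i}),\label{ib1}\\
&D_\tau X^{n+1}_{h,i}=(E_hu_h^{n+1})(X^{*n}_{h,i}),\qquad
F_i^n=-a_k(X_h^{n+\beta},\phi_i).\label{ib2}
\end{align}
We consider three schemes, of order $\kappa$ in time:
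\begin{center}
\begin{tabular}{llll}
(CN)& linearized Crank--Nicolson, & $\beta=\gamma=\frac12$, $\kappa=2$, & $\rho=0$;\\
(SE)& semi-implicit Euler, & $\beta=1$, $\gamma=0$, $\kappa=1$, & $\rho\ge0$;\\
(EX)& explicit elastic force, & $\beta=\gamma=0$, $\kappa=1$, & $\rho\ge0$.
\end{tabular}
\end{center}
Let $\xi^n(v)\in S_k$ have the nodal values $(E_hv)(X^{*n}_{h,i})$. All terms
in \eqref{ib1} have mean zero, so the scheme is equivalent to
$D_\tau X_h^{n+1}=\xi^n(u_h^{n+1})$ and
\begin{equation}\label{weak}
\rho\big(D_\tau u_h^{n+1}+N_h(u_h^n,u_h^{n+1}),v\big)_h
+(\nabla_hu_h^{n+1},\nabla_hv)_h=-a_k(X_h^{n+\beta},\xi^n(v)),\qquad v\in V_h .
\end{equation}
Substituting $X_h^{n+\beta}=X_h^n+\beta\tau\xi^n(u_h^{n+1})$ gives a positive
definite linear system. Each step is therefore uniquely solvable.

We assume that \eqref{pde1}--\eqref{ic} has a solution with the following
regularity.
\begin{itemize}
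\item[(A)] $X$ is smooth on $S\times[0,T]$, and each $X(\cdot,t)$ embeds $S$
in the open unit cube. The velocity is continuous. Both $u$ and $p$ are smooth
in $(x,t)$, up to the boundary, on each side of the moving surface
$X(S,t)$.
\end{itemize}
Constants $C$ may depend on this solution and on $S$, $T$, $\rho$, $\varphi$,
$c_0$ and the mesh regularity, but not on $h$, $k$, $\tau$ or $n$.

\begin{theorem}\label{main}
Assume {\rm(A)}. There are positive constants $h_0,\tau_0,c_1,C$ with the
following property. Let $h\le h_0$ and $\tau\le\tau_0$, and in the case of
{\rm(EX)} let also $\tau\le c_1h^2$. Then
\begin{equation}
\max_{0\le n\le N}\|X_h^n-X(\cdot,t_n)\|_{H^1(S)}
+\Big(\sum_{n=1}^{N-1}\tau\|E_hu_h^{n+1}-u(\cdot,t_n+\beta\tau)\|^2\Big)^{1/2}
\le C(\tau^\kappa+h^{1/2}).
\end{equation}
If $\rho>0$, then also
$\max_n\|E_hu_h^n-u(\cdot,t_n)\|\le C(\tau+h^{1/2})$.
\end{theorem}

For $\rho=0$ and $\beta\ge\frac12$, the proof uses the time-discrete system
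\begin{align}
&-\Delta U^{n+1}+\nabla P^{n+1}
=\int_S\Delta_SY^{n+\beta}\,\delta_0(x-Y^{*n})\,d\theta,\qquad
\dv U^{n+1}=0,\label{td1}\\
&D_\tau Y^{n+1}=U^{n+1}\circ Y^{*n},\qquad Y^0=X_0,\label{td2}
\end{align}
where $U^{n+1}$ and $P^{n+1}$ have mean zero. The error then splits as
\[
X_h^n-X(\cdot,t_n)=(X_h^n-\Pi_kY^n)+(\Pi_kY^n-Y^n)+(Y^n-X(\cdot,t_n)).
\]
Section 3 bounds the last two terms, and Section 4 the first.

We shall need the following truncation. For $\delta>0$ let $\mathcal K$ be the
convex set of scalar $q\in S_k$ with
$|q_i-q_j|\le\delta\dist(\theta_i,\theta_j)$ for all $i,j$. Let $L$ be the
projection onto $\mathcal K$ with respect to $\la\cdot,\cdot\ra_k$. On vectors
it acts componentwise.

\begin{lemma}\label{trunc}
Let $e,e'\in S_k$ and $B=\{i:(Le)_i\ne e_i\}$. Then $\overline{Le}=\bar e$ and
\[
|Le-Le'|_1\le C|e-e'|_1,\qquad
\mu(B)\le C\delta^{-2}\|\nabla_Se\|^2,\qquad
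\|\nabla_SLe\|\le C\|\nabla_Se\|,
\]
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
We may take $e$ and $e'$ scalar. Maxima, minima and positive parts are taken
nodewise. The function $g=Le$ is characterized by
\begin{equation}\label{vi}
\la e-g,q-g\ra_k\le0\qquad\text{for all }q\in\mathcal K .
\end{equation}
The choice $q=g\pm1$ gives $\bar g=\bar e$. Let $g'=Le'$. Take $q=\min(g,g')$
in \eqref{vi}, and $q=\max(g,g')$ in the inequality for $g'$. Their sum gives
$|(g-g')_+|_2^2\le\la e-e',(g-g')_+\ra_k$, so $L$ preserves order. As in
\cite{CT},
\[
|(g-g')_+|_1\le\overline{L\max(e,e')-g'}=|(e-e')_+|_1 .
\]
Exchanging $e$ and $e'$ proves the first bound.

For a marker $o$ put $d_i=\dist(\theta_i,\theta_o)$. Call $o$ regular if
\[
\sum_{d_i\le R}\mu_i|e_i-e_o|^2\le c\,\delta^2R^4\qquad\text{for all }R>0,
\]
where $c$ is a small constant fixed below. Suppose the mean of $|\nabla_Se|^2$
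is at most $c'\delta^2$ on every ball about $\theta_o$ of radius at least $k$.
If $c'$ is small, then $o$ is regular. This follows by summing Poincar\'e's
inequality over dyadic radii, and using on the smallest ball that $e$ is
piecewise linear. By the weak type bound for the maximal function, the other
markers have total weight at most $C\delta^{-2}\|\nabla_Se\|^2$.

We claim that $g_o=e_o$ if $o$ is regular. Subtract a constant so that
$e_o=0$. For $0\le q\in\mathcal K$, testing \eqref{vi} with $\min(g,q)$ gives
$|(g-q)_+|_2^2\le\la g,(g-q)_+\ra_k\le\la e,(g-q)_+\ra_k$. Hence
\begin{equation}\label{barrier}
|(g-q)_+|_2\le|e|_{2,\{g>q\}} .
\end{equation}
Suppose $g_o>0$. Among the markers with $g_i>\delta d_i/2$, let $z$ be one with
the largest $d_i$, and put $R=d_z$. If $R=0$, then \eqref{barrier} with
$q_i=\delta d_i/2$ gives $g_o\le0$. If $R>0$, take $q_i=\delta(d_i-R)_+$.
Then $\{g>q\}\subset\{d_i\le2R\}$. Moreover $g_i-q_i\ge\delta R/4$ at the
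markers within distance $R/8$ of $\theta_z$, and their weight is at least
$R^2/C$. So \eqref{barrier} gives $\delta^2R^4\le Cc\,\delta^2R^4$, which is
false for small $c$. Thus $g_o\le0$, and the same argument for $-e$ proves the
claim.

The bound for $\mu(B)$ follows. Finally, $\nabla_Sg=\nabla_Se$ on triangles
with no vertex in $B$, and $|\nabla_Sg|\le C\delta$ on the others.
\end{proof}

\section{Temporal error analysis}
In this section $\rho=0$, the scheme is (CN) or (SE), and $\|\cdot\|_s$ is the
norm of $H^s(S)$. For an embedding $Z$ of $S$, let $\Omega^+_Z$ be the region
enclosed by $Z(S)$ and $\Omega_Z^-$ the other side.

\begin{theorem}\label{temporal}
Assume {\rm(A)}. For small $\tau$, the system \eqref{td1}--\eqref{td2} has a
solution such that
\begin{equation}\label{terr}
\max_{0\le n\le N}\|Y^n-X(\cdot,t_n)\|_8
+\max_{1\le n<N}\|U^{n+1}-u(\cdot,t_n+\beta\tau)\|_{L^\infty}\le C\tau^\kappa
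\end{equation}
and, with $Z=Y^{*n}$,
\begin{equation}\label{treg}
\|Y^n\|_{C^6}+\|D_\tau Y^{n+1}\|_{C^2}
+\|U^{n+1}\|_{C^4(\overline{\Omega_Z^\pm})}
+\|P^{n+1}\|_{C^1(\overline{\Omega_Z^\pm})}\le C .
\end{equation}
\end{theorem}

For $f$ with $\int_Sf=0$, let $(U_Z,P_Z)$ be the Stokes flow of mean zero
driven by $\int_Sf\,\delta_0(x-Z)\,d\theta$. Put $\mathcal S(Z)f=U_Z\circ Z$.

\begin{lemma}\label{shape}
Let $l\ge7$ be an integer. If $Z$ and $Z'$ are sufficiently close to some
$X(\cdot,t)$ in $H^{l-1/2}(S)$, then
\begin{align*}
\|U_Z\|_{C^4(\overline{\Omega_Z^\pm})}+\|P_Z\|_{C^1(\overline{\Omega_Z^\pm})}
+\|\mathcal S(Z)f\|_{l-1/2}&\le C\|f\|_{l-3/2},\\
\|U_Z-U_{Z'}\|_{L^\infty}+\|(\mathcal S(Z)-\mathcal S(Z'))f\|_{l-1/2}
&\le C\|Z-Z'\|_{l-1/2}\|f\|_{l-3/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Omega^\pm$ be the sides of the smooth surface $\Gamma=X(S,t)$. Consider
the Stokes transmission problem with continuous velocity. Its data are a body
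force in $H^{l-2}(\Omega^\pm)$, a surface force in $H^{l-3/2}(\Gamma)$ and a
divergence in $H^{l-1}(\Omega^\pm)$. The total force and the mean of the
divergence are zero. By the variational theory and elliptic regularity
\cite{ADN}, there is a unique solution of mean zero in
$H^l(\Omega^\pm)\times H^{l-1}(\Omega^\pm)$. The solution operator is bounded
uniformly in $t$.

Extend $Z-X(\cdot,t)$ from $\Gamma$ to $\Omega$ by a bounded linear operator
from $H^{l-1/2}$ to $H^l$, and add the identity. This gives a diffeomorphism
$\Phi_Z$ with $\Phi_Z\circ X(\cdot,t)=Z$. Pull back the weak form of the
equations for $(U_Z,P_Z)$ by $\Phi_Z$. The force becomes
$\la f,v\circ X(\cdot,t)\ra$, which does not depend on $Z$, and the
coefficients are rational functions of $\nabla\Phi_Z$. The new operator maps
into the same data space, because the momentum form vanishes for constant $v$
and the constraint is in divergence form by Piola's identity.

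Since $H^{l-1}(\Omega^\pm)$ is an algebra, this operator is a Lipschitz
function of $Z$. By a Neumann series, so is its inverse near $X(\cdot,t)$.
Adding constants restores the means. The trace theorem and the embedding
$H^7\subset C^5$ give the assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{temporal}]
On a smooth surface, the Stokes single layer operator is a classical
pseudodifferential operator of order $-1$ with symmetric positive definite
principal symbol \cite{HW}. Periodicity only adds a smooth kernel.
G\aa rding's inequality therefore gives
\begin{equation}\label{garding}
-\la\mathcal S(Z)\Delta_Sq,q\ra_{H^8}\ge c\|q\|_{17/2}^2-C\|q\|_8^2
\end{equation}
for $Z=X(\cdot,t)$, uniformly in $t$. By Lemma \ref{shape} with $l=8$, it
remains true when $\|Z-X(\cdot,t)\|_8\le r_*$, for some $r_*>0$.

Write $X^n=X(\cdot,t_n)$ and $\epsilon^n=Y^n-X^n$. We argue by induction,
assuming $\|\epsilon^j\|_8\le r_*/4$ for $j\le n$. Then \eqref{garding} holds
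for $Z=Y^{*n}$ if $\tau$ is small. The next step reads
\[
Y^{n+\beta}-\beta\tau\,\mathcal S(Y^{*n})\Delta_SY^{n+\beta}=Y^n .
\]
By the Lax--Milgram lemma it has a solution $Y^{n+\beta}\in H^{17/2}$, which
determines $Y^{n+1}\in H^8$. The error satisfies
\[
D_\tau\epsilon^{n+1}-\mathcal S(Y^{*n})\Delta_S\epsilon^{n+\beta}
=(\mathcal S(Y^{*n})-\mathcal S(X^{*n}))\Delta_SX^{n+\beta}+r^n,
\]
where $r^n=\mathcal S(X^{*n})\Delta_SX^{n+\beta}-D_\tau X^{n+1}$. Taylor
expansion and Lemma \ref{shape} with $l=9$ give $\|r^0\|_8\le C\tau$, and
$\|r^n\|_8\le C\tau^\kappa$ for $n\ge1$.

Take the $H^8$ inner product with $\epsilon^{n+\beta}$. Since
$\beta\ge\frac12$,
\[
\tfrac12D_\tau\|\epsilon^{n+1}\|_8^2+c\|\epsilon^{n+\beta}\|_{17/2}^2
\le C\|\epsilon^{n+\beta}\|_8^2
+C\|\epsilon^{*n}\|_8\|\epsilon^{n+\beta}\|_{17/2}
+\|r^n\|_8\|\epsilon^{n+\beta}\|_8 .
\]
For $n=0$ this gives $\|\epsilon^1\|_8\le C\tau^2$. Gronwall's inequality then
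gives $\|\epsilon^{n+1}\|_8\le C\tau^\kappa$, which closes the induction for
small $\tau$.

It follows that $Y^n$ and $D_\tau Y^{n+1}$ are bounded in $H^8(S)\subset C^6$.
The statements about $U^{n+1}$ and $P^{n+1}$ follow from Lemma \ref{shape} with
$l=7$.
\end{proof}

\section{Spatial error analysis}
We compare the computed solution with a reference sequence
$(Y^n,U^{n+1},P^{n+1})$, chosen as follows.
\begin{itemize}
\item If $\rho=0$ and $\beta\ge\frac12$, it is the solution in Theorem
\ref{temporal}. We put $f^n=\Delta_SY^{n+\beta}$, $G^n=0$ and $\varrho=0$.
\item In the other cases $\gamma=0$. We put $Y^n=X(\cdot,t_n)$,
$(U^{n+1},P^{n+1})=(u,p)(\cdot,t_n)$, $f^n=\Delta_SY^n$,
$G^n=-\rho(u_t+u\cdot\nabla u)(\cdot,t_n)$ and $\varrho=\tau$.
\end{itemize}
In both cases \eqref{treg} holds, and $f^n$ and $G^n$ are bounded. The maps
$Z^n=Y^{*n}$ are uniformly bi-Lipschitz, and for $v\in H^1(\Omega)$,
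\begin{align}
&(\nabla U^{n+1},\nabla v)-(P^{n+1},\dv v)=\la f^n,v\circ Z^n\ra+(G^n,v),
\label{ref1}\\
&\|\Delta_SY^{n+\beta}-f^n\|_{L^\infty}
+\|D_\tau Y^{n+1}-U^{n+1}\circ Z^n\|_{W^{1,\infty}}\le C\varrho .\label{ref2}
\end{align}
Set
\[
e^n=X_h^n-\Pi_kY^n,\qquad \Theta=h+\varrho^2 .
\]
Define $f_k^n\in S_k$ by $\la f^n_k,q\ra_k=-a_k(\Pi_kY^{n+\beta},q)$. Taking
basis functions in \eqref{fem} shows that
\begin{equation}\label{fk}
\|f_k^n\|_{L^\infty}+\|D_\tau f_k^n\|_{L^\infty}\le C .
\end{equation}

\begin{theorem}\label{spatial}
Under the hypotheses of Theorem \ref{main},
\[
\max_n\|e^n\|_{H^1}^2+\rho\max_n\|E_hu_h^{n+1}-U^{n+1}\|^2
+\sum_{n=0}^{N-1}\tau\|E_hu_h^{n+1}-U^{n+1}\|^2\le C\Theta .
\]
In particular, for {\rm(CN)} and {\rm(SE)} in Stokes flow the bound is $Ch$,
independently of $\tau$.
\end{theorem}

\subsection{Basic inequalities}
A \emph{local average} is a map from functions on $\Omega$ to grid functions
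of the form $\mathcal Aq(y)=h^{-3}\int a((x-y)/h)q(x)\,dx$. Here $a$ is a fixed
bounded function with compact support and integral one, which may depend on the
component. Local averages are bounded in $L^2$. The grid functions $I_hw$ and
$\nabla_hI_hw$ are local averages of $w$ and $\nabla w$. For suitable local
averages,
\begin{equation}\label{adj}
(q,E_hv)=(\mathcal Aq,v)_h,\qquad
(q,\partial_l(E_hv)_\alpha)=(\mathcal Aq,\partial_l^hv_\alpha)_h .
\end{equation}
In the second identity the $l$-th factor $\varphi$ of the kernel is replaced by
$\tilde\varphi(r)=\sum_{j\ge0}\varphi'(r-j-\frac12)$. This function has compact
support and integral one, and
$\tilde\varphi(r+\frac12)-\tilde\varphi(r-\frac12)=\varphi'(r)$.

Suppose that $q$ is bounded, and has a bounded gradient off a Lipschitz
surface. Two local averages on the same grid then differ by $O(1)$ in a layer
of volume $O(h)$, and by $O(h)$ elsewhere. Hence
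\begin{equation}\label{avg}
\|\mathcal Aq-\mathcal A'q\|\le Ch^{1/2}.
\end{equation}

The value $E_hI_hw(x)$ depends only on $w$ within a distance $R_0h$ of $x$,
and $E_hI_h$ reproduces affine fields. Therefore
\begin{equation}\label{approx}
\|E_hI_hw-w\|_{W^{j,\infty}}\le Ch\|w\|_{W^{j+1,\infty}}\quad(j=0,1),\qquad
\|E_hI_hw\|_{W^{1,\infty}}\le C\|w\|_{W^{1,\infty}} .
\end{equation}

For $v\in V_h$ let $v^\sharp(x)$ be the maximum of $|\nabla_hv|$ within a
distance $Rh$ of $x$, where $R$ is a large fixed number. Then
$|\nabla E_hv|\le Cv^\sharp(x)$ within $Rh/2$ of $x$, and
\begin{equation}\label{inv}
\|E_hv\|+h\|\nabla_hv\|\le C\|v\|,\qquad
\|v\|+\|v^\sharp\|+h^{3/2}\|v^\sharp\|_{L^\infty}\le C\|\nabla_hv\| .
\end{equation}
Since $E_hv$ has mean zero,
$|E_hv(x)|\le C\int|\nabla E_hv(y)||x-y|^{-2}dy
\le C\int v^\sharp(y)(h+|x-y|)^{-2}dy$.
The last kernel convolved with itself is at most $C(h+|x-y|)^{-1}$. Schur's
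test thus gives, for any points $x_i$ and any set $B$ of markers,
\begin{equation}\label{schur}
\sum_{i\in B}\mu_i|E_hv(x_i)|^2
\le C\|\nabla_hv\|^2\sup_x\sum_{i\in B}\frac{\mu_i}{h+|x-x_i|},\qquad
\|E_hv\|_{L^\infty}\le Ch^{-1/2}\|\nabla_hv\| .
\end{equation}

\subsection{A comparison velocity}
Fix $n$ and drop it from the notation. Let $g=Le^*$, where $\delta$ is a small
constant fixed in the next proof. Put
\[
B=\{i:g_i\ne e_i^*\},\qquad \hat X_i=Z(\theta_i)+g_i,\qquad
Q=\Theta+\|e^*\|_{H^1}^2 .
\]
Let $\hat\xi(v)\in S_k$ have the nodal values $E_hv(\hat X_i)$. Off $B$ we have
$\hat X_i=X^*_{h,i}$, and so $\hat\xi(v)=\xi(v)$ there. By Lemma \ref{trunc},
\begin{equation}\label{bad}
\mu(B)+\|g\|_{H^1}^2\le CQ .
\end{equation}

\begin{lemma}\label{comp}
Let $\|e^*\|_{H^1}\le\delta$ and let $h$ be small. There is a divergence-free
field $w=w^{n+1}$ of mean zero such that, for all $v\in V_h$,
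\begin{align}
&\|w\|_{W^{1,\infty}}\le C,\qquad \|w-U\|\le CQ^{1/2},\label{c1}\\
&\|\hat\xi(v)\|_{L^4}+h^{1/2}\|\hat\xi(v)\|_{H^1}\le C\|\nabla_hv\|,\qquad
\|\hat\xi(v)\|^2\le C\|v\|\|\nabla_hv\|,\label{c2}\\
&|(\nabla_hI_hw,\nabla_hv)_h-\la f_k,\hat\xi(v)\ra_k-(G,E_hv)|
\le CQ^{1/2}\|\nabla_hv\|,\label{c3}\\
&\|\zeta\|_{H^1}\le CQ^{1/2},\qquad\text{where }
\zeta=\xi(I_hw)-\Pi_kD_\tau Y^{n+1}.\label{c4}
\end{align}
\end{lemma}

\begin{proof}
Let $\Gamma=Z(S)$, and let $d$ be the signed distance to $\Gamma$, positive in
$\Omega_Z^+$. In a tube $|d|<4r_0$ of uniform width let $\nu=\nabla d$, and let
$\vartheta(x)\in S$ label the point of $\Gamma$ nearest to $x$. Fix a smooth
cutoff $\chi$ supported in $(-r_0,r_0)$, with $\chi=1$ on $[-r_0/2,r_0/2]$.

\emph{Step 1: the singular part of $U$.}
Since $U$ is continuous and divergence free, the jump of $\nabla U$ across
$\Gamma$ is $\mathsf j\otimes\nu$ with $\mathsf j\cdot\nu=0$. Extend $\mathsf j$
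constantly along normals, and put
\[
A=\tfrac12\chi(d)\,d_+^2\,\mathsf j\times\nu,\qquad \tilde U=U-\curl A .
\]
Near $\Gamma$ we have $\curl A=d_+\mathsf j+O(d_+^2)$. So $\nabla\tilde U$ has
no jump, and $\|\tilde U\|_{W^{2,\infty}}\le C$. The field $A$ is bounded in
$W^{2,\infty}(\Omega)$ and vanishes in $\Omega_Z^-$. It satisfies
$|\nabla A|\le C|d|$, and $\tilde U=U$ on $\Gamma$.

\emph{Step 2: a change of variables.}
Let $\varepsilon=8R_0h$ and $\sigma=\varepsilon+|d|$. Fix a mollifier $\psi$
supported in the unit ball of $\R^3$, and define
\[
\mathcal Jq(x)=\chi(d)\int q\big(\vartheta(x-\sigma y)\big)\psi(y)\,dy,\qquad
m=\mathcal Jg+\varepsilon\chi(d)\nu,\qquad \Phi=\id+m .
\]
Let $\mathfrak a(x)$ be the mean of $|g|+|\nabla_Sg|$ over the ball in $S$ with
centre $\vartheta(x)$ and radius $C\sigma$. Put the first derivative on $g$
and the second on $\psi$. This gives, in the tube and off $\Gamma$,
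\begin{equation}\label{m}
|m|+|\nabla m|+\sigma|\nabla^2m|\le C(\mathfrak a+\varepsilon),\qquad
\|\mathfrak a\|_{L^\infty}\le C\delta,\qquad\|\mathfrak a\|\le C\|g\|_{H^1}.
\end{equation}
Here $C$ does not depend on $\delta$. We used $|\bar g|=|\overline{e^*}|\le
C\delta$ to bound $\|g\|_{L^\infty}$.

At $y_i=Z(\theta_i)-\varepsilon\nu$ we have
$\Phi(y_i)=Z(\theta_i)+\mathcal Jg(y_i)$, and hence
$|\Phi(y_i)-\hat X_i|\le C\delta\varepsilon$. Fix $\delta$ so small that, for
small $h$,
\[
\|\nabla m\|_{L^\infty}\le\tfrac12,\qquad|\Phi(y_i)-\hat X_i|\le\varepsilon/8 .
\]
Then $\Phi$ is a bi-Lipschitz bijection of $\Omega$, and $\Psi=\Phi^{-1}$ has
Lipschitz constant at most $2$. It maps the ball of radius $R_0h$ about
$\hat X_i$ into the ball of radius $\varepsilon/2$ about $y_i$. The latter lies
in $\Omega_Z^-$.

\emph{Step 3: the field $w$.}
Define
\begin{equation}\label{w}
w=\tilde U+\curl(A\circ\Psi).
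\end{equation}
By Step 2,
\begin{equation}\label{blind}
E_hI_hw(\hat X_i)=E_hI_h\tilde U(\hat X_i)\qquad\text{for all }i.
\end{equation}
The function $A\circ\Psi$ is $C^1$, because $\nabla A=0$ on $\Gamma$. In its
second derivatives, $\nabla^2m$ occurs only multiplied by $\nabla A$. Thus
\[
|w-U|+|\nabla w-(\nabla U)\circ\Psi|
\le C\big(|m|+|\nabla m|+\sigma|\nabla^2m|\big)\circ\Psi .
\]
With \eqref{m} this proves \eqref{c1} and
\begin{equation}\label{gradw}
\|\nabla w-(\nabla U)\circ\Psi\|\le CQ^{1/2}.
\end{equation}

\emph{Step 4: traces.}
Let $\hat Z=\Phi\circ Z$ and $\tilde v=E_hv$. If $\theta_i$ is a vertex of the
triangle containing $\theta$, then $|\hat X_i-\hat Z(\theta)|\le Ch$.
Neighbouring points $\hat X_i$ are at most $Ck$ apart. Hence
\[
|\hat\xi(v)-\tilde v\circ\hat Z|+h|\nabla_S\hat\xi(v)|
\le Ch\,v^\sharp\circ\hat Z .
\]
A given grid point is within $Rh$ of $\hat Z(\theta)$ only for $\theta$ in a
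set of area $Ch^2$. Therefore
\begin{equation}\label{sharp}
h^{1/2}\|v^\sharp\circ\hat Z\|+h\|v^\sharp\circ\hat Z\|_{L^4}
\le C\|\nabla_hv\| .
\end{equation}
The trace inequalities on $\Gamma$, applied to $\tilde v\circ\Phi$, give
$\|\tilde v\circ\hat Z\|_{L^4}\le C\|\tilde v\|_{H^1}$ and
$\|\tilde v\circ\hat Z\|^2\le C\|\tilde v\|\|\tilde v\|_{H^1}$. Together with
\eqref{inv}, these bounds prove \eqref{c2}.

\emph{Step 5: the fluid equation.}
Write $\approx$ for equality up to $CQ^{1/2}\|\nabla_hv\|$, and let
$\mathbb T=\nabla U-PI$. By \eqref{gradw}, \eqref{adj} and \eqref{avg},
\[
(\nabla_hI_hw,\nabla_hv)_h\approx((\nabla U)\circ\Psi,\nabla\tilde v).
\]
Also
$(P\circ\Psi,\dv\tilde v)=\sum_\alpha(\mathcal A_\alpha(P\circ\Psi),
\partial^h_\alpha v_\alpha)_h$.
Since $\dv_hv=0$, we may replace $\mathcal A_\alpha$ by
$\mathcal A_\alpha-\mathcal A_1$, so this term is $\approx0$ by \eqref{avg}.
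Now change variables, using $\|\nabla m\|\le CQ^{1/2}$ and the boundedness of
$\mathbb T$. By \eqref{ref1},
\[
(\mathbb T\circ\Psi,\nabla\tilde v)\approx(\mathbb T,\nabla(\tilde v\circ\Phi))
=\la f,\tilde v\circ\hat Z\ra+(G,\tilde v\circ\Phi).
\]
We have $\|\tilde v\circ\Phi-\tilde v\|_{L^1}\le C\|m\|\|\nabla\tilde v\|$, so
$(G,\tilde v\circ\Phi)\approx(G,\tilde v)$. Finally, Step 4, \eqref{ref2} and
\eqref{fem} give
\[
\la f,\tilde v\circ\hat Z\ra\approx\la\Delta_SY^{n+\beta},\hat\xi(v)\ra
\approx\la f_k,\hat\xi(v)\ra_k .
\]
This proves \eqref{c3}.

\emph{Step 6: the marker equation.}
For $i\notin B$, \eqref{blind} gives
\[
\zeta_i=(E_hI_h\tilde U-\tilde U)(X^*_{h,i})
+\big[\tilde U(X^*_{h,i})-\tilde U(Z(\theta_i))\big]
+(U\circ Z-D_\tau Y^{n+1})(\theta_i).
\]
Take differences along edges, and use \eqref{approx}, \eqref{ref2} and
$\tilde U\in W^{2,\infty}$. On a triangle with no vertex in $B$ we obtain
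\[
|\zeta|+|\nabla_S\zeta|\le C\big(h+\varrho+|\nabla_Se^*|+\max|e^*|\big),
\]
the maximum being over that triangle. On the other triangles, \eqref{approx}
and \eqref{c1} give $|\zeta|+|\nabla_S\zeta|\le C(1+|\nabla_Se^*|)$. Their area
is at most $C\mu(B)\le CQ$, and \eqref{c4} follows.
\end{proof}

Put $\eta^{n+1}=u_h^{n+1}-I_hw^{n+1}\in V_h$. If $\rho>0$, put also
$w^0=w^1-\tau u_t(\cdot,0)$ and $\eta^0=u_h^0-I_hw^0$. Define
\begin{gather*}
\mathcal H^n=\en{e^n}^2+\rho\|\eta^n\|^2,\qquad
Q_n=\Theta+\max_{j\le n}\mathcal H^j,\\
\mathcal D^{n+1}=\|\nabla_h\eta^{n+1}\|^2
+(\beta-\tfrac12)_+\,\tau\en{D_\tau e^{n+1}}^2,\qquad
\mathcal D^0=0,\qquad \mathfrak d_n=(\mathcal D^n+\Theta)^{1/2}.
\end{gather*}
At step $n$ we have $Q\le CQ_n$. Since $e^0=0$, \eqref{c1} gives
$\mathcal H^0\le C\Theta$. The next lemma bounds the inertial residual
\[
\mathcal R^n(v)=\big(D_\tau I_hw^{n+1}+N_h(u_h^n,I_hw^{n+1}),v\big)_h
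-\big((u_t+u\cdot\nabla u)(\cdot,t_n),E_hv\big).
\]

\begin{lemma}\label{inertia}
Let $\rho>0$, let $h$ be small, and let $\|e^j\|_{H^1}\le\delta$ for $j\le n$.
Then, with $D_\tau e^0=0$,
\[
|\mathcal R^n(v)|\le C\big(Q_n^{1/2}+|D_\tau e^n|_1\big)\|\nabla_hv\|,
\qquad v\in V_h .
\]
\end{lemma}

\begin{proof}
Write $u^n=u(\cdot,t_n)$. By \eqref{adj},
$(u^n\cdot\nabla u^n,E_hv)=-(\mathcal A(u^n\otimes u^n),\nabla_hv)_h$. Sum by
parts in $N_h$, and use that $u^n$ and $w^{n+1}$ are bounded and Lipschitz. The
two convection terms then differ by at most
\[
C\big(\|u_h^n-I_hu^n\|+\|w^{n+1}-u^n\|+h\big)\|\nabla_hv\|
\le CQ_n^{1/2}\|\nabla_hv\| .
\]

For $n=0$ we have $D_\tau w^1=u_t(\cdot,0)$, and \eqref{avg} finishes the
proof. For $n\ge1$, \eqref{w} gives
\[
D_\tau w^{n+1}=\frac1\tau\int_{t_{n-1}}^{t_n}u_t\,dt+\curl D_\tau\Sigma^n,
\qquad \Sigma^n=A^n\circ\Psi^n-A^n .
\]
For $t\in[t_{n-1},t_n]$, the difference $u_t(\cdot,t)-u_t(\cdot,t_n)$ is
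bounded in a layer of width $C\tau$ and is $O(\tau)$ elsewhere. By the trace
inequality, its inner product with $E_hv$ is at most $C\tau\|E_hv\|_{H^1}$.
With \eqref{avg}, the terms containing $u_t$ contribute at most
$C\Theta^{1/2}\|\nabla_hv\|$.

Since $\partial_l^h=\partial_lb_l$, each component of $I_h\curl\Sigma$ is a sum
of differences $\partial^h_l$ of local averages of $\Sigma$. So
$|(I_h\curl D_\tau\Sigma^n,v)_h|\le C\|D_\tau\Sigma^n\|\|\nabla_hv\|$.

To bound $D_\tau\Sigma^n$, interpolate linearly in $t$ between $g^{n-1}$ and
$g^n$. Carry out Steps 1 and 2 with this $g(t)$, $Z=X(\cdot,t)$ and
$U=u(\cdot,t)$. The bounds \eqref{m} persist because $\mathcal K$ is convex.
For $\Sigma(t)=A\circ\Psi-A$ we have
\[
\Sigma_t=A_t\circ\Psi-A_t-\big(\nabla A\,(\nabla\Phi)^{-1}m_t\big)\circ\Psi,
\qquad |m_t-\mathcal JD_\tau g^n|\le C(\mathfrak a+\varepsilon).
\]
The field $A_t$ is Lipschitz in $x$, and $|\nabla A|\le C\sigma$. Hence
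$\|\Sigma_t\|\le CQ_n^{1/2}+C\|\sigma\mathcal JD_\tau g^n\|$.

On each level set of $d$, the function $\mathcal Jq$ has $L^1$ norm at most
$C\|q\|_{L^1}$ and maximum at most $C\sigma^{-2}\|q\|_{L^1}$. Thus
$\|\sigma\mathcal Jq\|\le C\|q\|_{L^1}$. Finally,
$|D_\tau g^n|_1\le C|D_\tau e^n|_1$ by Lemma \ref{trunc}.
\end{proof}

\subsection{The energy inequality}
We shall prove by induction that, for a constant $K$ chosen at the end,
\begin{equation}\label{ind}
\mathcal H^j+\sum_{l=1}^j\tau\mathcal D^l\le K\Theta .
\end{equation}
Assume \eqref{ind} for $j\le n_0$, where $n_0<N$, and let $n\le n_0$. We
distinguish three kinds of constants. The letter $C$ is independent of $K$,
while $C_K$ may depend on $K$. The letter $\omega$ denotes a quantity that, for
fixed $K$, tends to zero as $(h,\tau)\to(0,0)$, uniformly in $k$ and $n_0$.
For small $h$ and $\tau$, Lemmas \ref{comp} and \ref{inertia} apply.

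Write $\eta=\eta^{n+1}$, $\xi=\xi^n(\eta)$, $\hat\xi=\hat\xi^n(\eta)$ and
$\mathfrak d=\mathfrak d_{n+1}$. By \eqref{ib2},
\begin{equation}\label{de}
D_\tau e^{n+1}=\xi+\zeta=(\hat\xi+\zeta)+1_B(\xi-\hat\xi).
\end{equation}
There are two cases.
\begin{itemize}
\item \emph{Case I: $\varrho^2\le h$.} Then $\Theta\le2h$ and $\mu(B)\le C_Kh$.
This includes (EX). Because of the splitting, it also includes (CN) and (SE) in
Stokes flow for every time step.
\item \emph{Case II: $\varrho^2>h$.} Then the scheme is (SE) with $\rho>0$, and
$\tau^2\le\Theta\le2\tau^2$.
\end{itemize}
In Case I we use \eqref{schur} and \eqref{c4}. In Case II we use
$H^1(S)\subset L^8(S)$, which gives
$|D_\tau e^{n+1}|_{1,B}\le C\mu(B)^{7/8}\en{D_\tau e^{n+1}}
\le C_K\tau^{5/4}\mathfrak d$. Thus
\begin{equation}\label{crude}
|D_\tau e^{n+1}|_{1,B}\le
\begin{cases}
C_K\Theta^{1/2}\mathfrak d&\text{in Case I},\\
\omega\,\Theta^{1/2}\mathfrak d&\text{in Case II}.
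\end{cases}
\end{equation}
In both cases \eqref{de}, \eqref{c2} and \eqref{c4} now give
\begin{equation}\label{l1}
|D_\tau e^{n+1}|_1\le C\|\eta\|^{1/2}\|\nabla_h\eta\|^{1/2}+CQ_n^{1/2}
+\omega\,\mathfrak d .
\end{equation}

Take $v=\eta$ in \eqref{weak}. Use \eqref{c3}, \eqref{de} and
$(N_h(u_h^n,\eta),\eta)_h=0$. The result is
\begin{align*}
&\rho(D_\tau\eta^{n+1},\eta)_h+\|\nabla_h\eta\|^2
+a_k(e^{n+\beta},D_\tau e^{n+1})\\
&\qquad\le\mathcal B^n+a_k(e^{n+\beta},\zeta)-\la f_k,1_B(\hat\xi+\zeta)\ra_k
-\rho\mathcal R^n(\eta)+CQ_n^{1/2}\|\nabla_h\eta\|,
\end{align*}
where
\[
\mathcal B^n=\la f_k^n,1_BD_\tau e^{n+1}\ra_k
\]
is the power of the reference force on the markers in $B$. Add
$\overline{e^{n+\beta}}\cdot\overline{D_\tau e^{n+1}}$ to both sides. The left
side is then at least
\[
\tfrac12D_\tau\mathcal H^{n+1}+\|\nabla_h\eta\|^2
+(\beta-\tfrac12)\tau\en{D_\tau e^{n+1}}^2 .
\]
On the right, the added term is bounded by \eqref{l1}. The second and third
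terms are bounded by \eqref{bad}, \eqref{c2} and \eqref{c4}. For
$\mathcal R^n$ we use Lemma \ref{inertia}, together with \eqref{l1} at the
previous step.

For (EX), the term $\frac12\tau\en{D_\tau e^{n+1}}^2$ must be moved to the
right. On triangles with a vertex in $B$, \eqref{inv} gives
$|\nabla_S\xi|\le Ch^{-3/2}\|\nabla_h\eta\|(1+|\nabla_Se^*|)$, and elsewhere
$\xi=\hat\xi$. So
$\en{D_\tau e^{n+1}}^2\le C_Kh^{-2}\|\nabla_h\eta\|^2+CQ_n$. The term is
absorbed when $\tau\le c_1h^2$, with $c_1$ small depending on $K$.

By Young's inequality, for all three schemes,
\begin{equation}\label{energy}
D_\tau\mathcal H^{n+1}+2\mathcal D^{n+1}
\le CQ_{n+1}+\tfrac14(\mathcal D^{n+1}+\mathcal D^n)+2\mathcal B^n .
\end{equation}
Bounding $\mathcal B^{n_0}$ by \eqref{crude}, we get the preliminary estimate
\begin{equation}\label{prelim}
\mathcal H^{n_0+1}+\sum_{n=0}^{n_0}\tau\,\mathfrak d_{n+1}^2\le C_K\Theta .
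\end{equation}
The dependence on $K$ here comes from the last term in \eqref{riccati}. The
next lemma removes it.

\subsection{The exceptional markers}
\begin{lemma}\label{key}
Under the induction hypothesis, for every $n_1\le n_0$,
\[
\sum_{n=0}^{n_1}\tau\mathcal B^n
\le\sum_{n=0}^{n_1}\tau\big(CQ_n+\tfrac18\mathcal D^{n+1}\big)+\omega\,\Theta .
\]
\end{lemma}

\begin{proof}
By \eqref{prelim}, terms of the form $\omega\Theta^{1/2}\mathfrak d$ or
$\omega\mathfrak d^2$ sum to $\omega\Theta$. So Case II follows from
\eqref{crude}, and we consider Case I.

\emph{Step 1: scales.}
Let $\Lambda$ be the set of powers of two in $[h^{-2/5},h^{-9/20}]$. Their
number $J$ is comparable to $|\log h|$. Put $r=\tau$ if
$J^{-1/4}h^{1/2}\le\tau\le h^{1/2}$, and $r=h^{1/2}$ otherwise. Then
\begin{equation}\label{r}
J^{-1/4}h^{1/2}\le r\le h^{1/2},\qquad\text{and either }\ r\le\tau\ \text{ or }\
\tau\le J^{-1/4}r .
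\end{equation}

For $\lambda\in\Lambda$ let $\tilde H_\lambda=\exp(\lambda^{-2}\Delta_S)$ and
$H_\lambda=\Pi_k\tilde H_\lambda$. For $q\in S_k$,
\begin{gather}
\|H_\lambda q\|_{L^\infty}\le C\lambda^{2/s}\|q\|_{L^s}\quad(s\ge1),\qquad
\|\nabla_S\tilde H_\lambda q\|_{L^\infty}\le C\lambda\|q\|_{H^1},\label{heat}\\
\|H_\lambda q\|\le C\|q\|,\qquad
\sum_{\lambda\in\Lambda}\lambda^2\|q-H_\lambda q\|^2\le C\|q\|_{H^1}^2 .
\label{LP}
\end{gather}
The bounds \eqref{heat} are the usual smoothing estimates for the heat
semigroup on a closed surface. For $\tilde H_\lambda$, \eqref{LP} follows from
the spectral theorem, since
$\sum_\lambda\lambda^2(1-e^{-x/\lambda^2})^2\le Cx$ for $x\ge0$. The
interpolation error is at most $Ck^2\|\tilde H_\lambda q\|_{H^2}$, which is
admissible because $k\lambda\le C$.

Fix $\lambda$ and set $z^n=e^n-H_\lambda e^n$. By \eqref{c2}, \eqref{c4} and
\eqref{schur}, the two parts of \eqref{de} satisfy
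\[
|\hat\xi+\zeta|_4\le C_K\mathfrak d,\qquad
|\xi-\hat\xi|_{1,B}\le C_Kh^{1/2}\mathfrak d,\qquad
|\xi-\hat\xi|_{2,B}\le C_K\mathfrak d .
\]
Since $\lambda^{1/2}\le\lambda^2h^{1/2}$, it follows that
\begin{equation}\label{low}
\|H_\lambda D_\tau e^{n+1}\|_{L^\infty}\le C_K\lambda^2h^{1/2}\mathfrak d,\qquad
|D_\tau z^{n+1}|_2\le C_K\mathfrak d .
\end{equation}

\emph{Step 2: decomposition.}
Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $z\in\R^3$ put
\[
T_r(z)=\chi_0(|z|/r)\,z,\qquad F_r(z)=z-T_r(z).
\]
Then $|T_r|\le2r$, $|DT_r|\le C$ and $|D^2T_r|\le C/r$. Also $F_r(z)=0$ for
$|z|\le r$, and $|F_r(z)|\le|z|^2/r$. At each marker,
\begin{align*}
1_BD_\tau e^{n+1}
&=D_\tau F_r(z^{n+1})-1_{B^c}D_\tau F_r(z^{n+1})
+1_BH_\lambda D_\tau e^{n+1}+1_BD_\tau T_r(z^{n+1})\\
&=:I_1^n+I_2^n+I_3^n+I_4^n .
\end{align*}
By \eqref{fk}, it suffices to bound $I_2^n$, $I_3^n$ and $I_4^n$ in the norm
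$|\cdot|_1$.

\emph{Step 3: the terms $I_1$, $I_2$, $I_3$.}
By \eqref{LP}, \eqref{prelim} and \eqref{r},
\[
|F_r(z^n)|_1\le C_K\lambda^{-2}h/r\le C_KJ^{1/4}h^{13/10}\qquad(n\le n_0+1).
\]
Summation by parts and \eqref{fk} therefore give
\begin{equation}\label{I1}
\Big|\sum_{n=0}^{n_1}\tau\la f_k^n,I_1^n\ra_k\Big|\le\omega h .
\end{equation}

Next put $y^n_\lambda=\lambda^2r^{-2}(|z^n|_2^2+|z^{n+1}|_2^2)$. The same three
estimates give
\begin{equation}\label{y}
\sum_{\lambda\in\Lambda}y^n_\lambda\le C_Kh/r^2\le C_KJ^{1/2}.
\end{equation}
The term $I_2^n$ vanishes outside the set $W$ of markers at which $|z^n|>r$ or
$|z^{n+1}|>r$. This set has weight
$\mu(W)\le\lambda^{-2}y^n_\lambda\le C_KJ^{1/2}h^{4/5}$. Off $B$ we have
$D_\tau z^{n+1}=\hat\xi+\zeta-H_\lambda D_\tau e^{n+1}$. By H\"older's
inequality and \eqref{low},
\begin{equation}\label{I2}
|I_2^n|_1\le C_K\big(\mu(W)^{3/4}+\mu(W)\lambda^2h^{1/2}\big)\mathfrak d
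\le(\omega+C_Ky^n_\lambda)\,h^{1/2}\mathfrak d .
\end{equation}
Since $\mu(B)\lambda^2\le C_Kh^{1/10}$, \eqref{low} also gives
\begin{equation}\label{I3}
|I_3^n|_1\le\omega\,h^{1/2}\mathfrak d .
\end{equation}

\emph{Step 4: the term $I_4$.}
If $r\le\tau$, then $|I_4^n|\le4$ and so $|I_4^n|_1\le CQ_n$. Otherwise
$\tau\le J^{-1/4}r$, and we let $B_1=\{i\in B:|z_i^{*n}|\le2r\}$.

On $B\setminus B_1$ we have $DT_r(z^{*n})=0$. The segment from $z^n$ to
$z^{n+1}$ lies within $\tau(|D_\tau z^n|+|D_\tau z^{n+1}|)$ of $z^{*n}$, where
$D_\tau z^0=0$. Hence, on this set,
\[
|I_4^n|\le C\frac\tau r\big(|D_\tau z^n|+|D_\tau z^{n+1}|\big)|D_\tau z^{n+1}| .
\]
By \eqref{low},
$|I_4^n|_{1,B\setminus B_1}\le\omega(\mathfrak d_n^2+\mathfrak d_{n+1}^2)$.

The markers in $B_1$ cannot concentrate. Indeed,
$\|\nabla_S\tilde H_\lambda e^*\|_{L^\infty}\le C_Kh^{1/20}$ by \eqref{heat}.
So for small $h$ the map $Z+\tilde H_\lambda e^*$ is bi-Lipschitz, with
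constants independent of $K$. For $i\in B_1$, the point $X^*_{h,i}$ is within
$2r$ of the image of $\theta_i$ under this map. The markers of $B_1$ that lie in
a ball of radius $s\ge h$ thus have weight at most $C(s+r)^2\le C(s^2+h)$.
Summing over dyadic $s$ between $h$ and $1$, we get
\[
\sup_x\sum_{i\in B_1}\frac{\mu_i}{h+|x-X^*_{h,i}|}
\le C\sum_s\frac{s^2+h}{s}\le C .
\]
By \eqref{schur}, $|\xi|_{2,B_1}\le C\|\nabla_h\eta\|$. On $B_1$ we have
$|I_4^n|\le C(|\xi|+|\zeta|+|I_3^n|)$. With \eqref{bad}, \eqref{c4} and
\eqref{I3}, we obtain under either alternative in \eqref{r}
\begin{equation}\label{I4}
|I_4^n|_1\le CQ_n^{1/2}\|\nabla_h\eta\|+CQ_n
+\omega(\mathfrak d_n^2+\mathfrak d_{n+1}^2).
\end{equation}

\emph{Step 5: averaging.}
The bounds \eqref{I1} and \eqref{I2}--\eqref{I4} are uniform in $\lambda$, and
$\mathcal B^n$ does not depend on $\lambda$. We may therefore average them over
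$\Lambda$. By \eqref{y}, the factor $C_Ky_\lambda^n$ in \eqref{I2} becomes
$C_KJ^{-1/2}=\omega$. Young's inequality applied to the first term of
\eqref{I4} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spatial}]
Sum \eqref{energy} and apply Lemma \ref{key}. Once $\omega\le1$, we get for all
$n_1\le n_0$
\[
\mathcal H^{n_1+1}+\sum_{n=1}^{n_1+1}\tau\mathcal D^n
\le C\Theta+C\sum_{n=0}^{n_1}\tau Q_{n+1}.
\]
For small $\tau$, Gronwall's inequality bounds the left side by $C_*\Theta$,
with $C_*$ independent of $K$. Enlarge $C_*$ so that
$\mathcal H^0\le C_*\Theta$. Now choose $K=C_*$, and afterwards $h_0$, $\tau_0$
and $c_1$. Then \eqref{ind} holds for $j=n_0+1$, and by induction for all
$j\le N$.

Finally, \eqref{approx}, \eqref{inv} and \eqref{c1} give
\[
\|E_hu_h^{n+1}-U^{n+1}\|\le C\big(\|\eta^{n+1}\|+\Theta^{1/2}\big),\qquad
\|\eta^{n+1}\|\le C\|\nabla_h\eta^{n+1}\| .\qedhere
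\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{treg}, $\|\Pi_kY^n-Y^n\|_{H^1}\le Ck\le Ch$. If $\rho=0$ and
$\beta\ge\frac12$, combine this with Theorems \ref{temporal} and
\ref{spatial}. In the other cases the reference is the exact solution and
$\Theta=h+\tau^2$. The result then follows from Theorem \ref{spatial}, because
$u$ is Lipschitz in $(x,t)$.
\end{proof}

\section{Conclusions}
The immersed boundary method converges for a Hookean membrane of any genus in
three dimensions, on every time interval on which the solution is piecewise
smooth. The semi-implicit Euler scheme needs no relation between $\tau$ and
$h$, with or without inertia. The same holds for the linearized Crank--Nicolson
scheme in Stokes flow. That scheme has no numerical dissipation, and it is the
time-discrete system that keeps the squared error at the scale $h$ required by
Lemma \ref{key}.

The result has the following limits. The rate $h^{1/2}$ is an upper bound, and
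we have not proved first order in weaker norms. The gain in Lemma \ref{key} is
logarithmic, so the threshold $h_0$ given by the proof is very small. The
condition $\tau\le c_1h^2$ for the explicit scheme comes from the exceptional
markers and may be stronger than necessary. Nonlinear elastic laws are not
covered, and no numerical experiments are reported here.

\end{document}
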